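# Densest k-Subgraph is quasi-NP-hard to approximate, and one half is optimal for capacitated assortment optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Unless NP has quasi-polynomial-time algorithms, Densest $k$-Subgraph cannot be approximated within a factor $2^{(\log N)^{1/3-\varepsilon}}$. The same holds for Minimum $k$-Union and for cardinality-constrained assortment optimization under decision forests of depth two. Under the same assumption, $1/2$ is the exact approximation threshold for cardinality-constrained assortment optimization under the Markov chain choice model, and for Max-DiCut with a cardinality constraint. The reduction is deterministic and starts directly from 3-colorability. Its main idea is to evaluate an algebraic proof at the points $(y-u)^\ell$ of the ring $\mathbb F_p[y]$. At these points, a single value almost always identifies a local view within any family of views that is not too large.

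## 1. Introduction

In assortment optimization, a seller chooses which products to offer so as to maximize expected revenue under a model of customer choice. Akchen and Mišić [2] study this problem for *decision forests*. A decision forest is a distribution over binary trees whose inner nodes test whether a product is offered and whose leaves name a purchase.

Their theme is the tradeoff between the expressiveness of a choice model and its tractability. For the unconstrained problem at depth $d$, they give a $2^d$-approximation and prove $2^{d-o(d)}$ hardness. Their large-scale experiments also limit the number of products offered, and the approximation guarantee does not cover this constraint. The constrained problem was unresolved even for the Markov chain model [7], where the best guarantee is $1/2-\varepsilon$ and only APX-hardness was known [10, 22].

We address both questions by proving a new hardness theorem for Densest $k$-Subgraph (D$k$S), the problem of finding $k$ vertices of a graph that span the most edges.

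### Previous work on D$k$S

The best approximation factor on $n$-vertex graphs is $O(n^{1/4+\varepsilon})$ [6]. The known lower bounds fall into two groups.

**Some constant factor.** Feige [13] excludes a PTAS under a hypothesis on random 3SAT. Khot [16] excludes one unless NP has randomized subexponential algorithms. Rashkovits [20] recently obtained a small constant gap by a polynomial-time reduction from a Weighted Cut Gap problem.

**Large factors, under stronger hypotheses.** Every constant factor is excluded under the Small-Set Expansion Hypothesis [19] and under average-case hypotheses [3]. A factor $2^{(\log n)^c}$ is excluded under a conjecture on low-degree 2-CSPs [9]. Manurangsi [17] excluded almost polynomial factors under the Exponential Time Hypothesis. Refutations of that hypothesis were announced in October 2026 (see [18]). His revised theorem excludes $2^{(\log n)^{1-\varepsilon}}$ if 3SAT on $v$ variables needs time $2^{v^{1-o(1)}}$.

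Let $\mathrm{QP}=\mathrm{DTIME}(2^{(\log n)^{O(1)}})$. To our knowledge, the standard assumption $\mathrm{NP}\not\subseteq\mathrm{QP}$ was not known to exclude even a factor-2 approximation for D$k$S.

### Results

**Theorem 1.** Assume $\mathrm{NP}\not\subseteq\mathrm{QP}$ and fix $\varepsilon>0$. None of the following problems has a polynomial-time $2^{(\log N)^{1/3-\varepsilon}}$-approximation on inputs of size $N$:

1. Densest $k$-Subgraph.
2. Minimum $k$-Union [8]: choose $k$ sets from a given family so as to minimize their union.
3. Cardinality-constrained assortment optimization under a decision forest of depth two, even with unit prices and equally likely trees.

At depth one, revenue is affine in the indicator vector of the assortment, so sorting solves the problem. Depth two is therefore the first hard case. Without the constraint, depth two has a 4-approximation [2].

**Theorem 2.** Assume $\mathrm{NP}\not\subseteq\mathrm{QP}$ and fix $\varepsilon>0$. For each cardinality-constrained problem below, no polynomial-time algorithm guarantees a fraction $1/2+\varepsilon$ of the optimum. The threshold of each problem is therefore exactly $1/2$.

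| Problem | Known guarantee | Previous hardness |
|---|---|---|
| (a) Assortments under the Markov chain model | $1/2-\varepsilon$ [10, 22] | APX-hard [10] |
| (b) Weighted Max-DiCut | $1/2$ [1] | about $0.828$, from Unique Games [11] |
| (c) Assortments under rankings of length at most two | $1/2$, via [1] | APX-hard (contains maximum vertex coverage) |
| (d) Assortments with customization under a mixture of multinomial logits | $1/2-\varepsilon$ [22] | $1-1/e$ [12] |

The hard assortment instances have only two distinct prices. Udwani [22] proved a $1/2$ barrier for abstract submodular order functions in the value-oracle model. That barrier does not apply to these explicitly given problems.

Both theorems follow from one gap reduction. In a bipartite graph, let $\Gamma(T)$ be the neighborhood of $T$ and let $e(T,B)$ count the edges between $T$ and $B$. Logarithms are to base 2.

**Theorem 3.** There is a deterministic algorithm that takes a graph $G$ on $n$ vertices, with $n$ sufficiently large, and an integer $r\ge m:=2\lceil\log n\rceil$. It runs in time $2^{O(m^{27}r^3)}$ and outputs a bipartite graph with sides $X,Y$, together with positive integers $Q,k_X,k_Y\le 2^{O(m^{27}r^3)}$, where $k_X\ge 2^r$. Every vertex of $X$ has degree $Q$, and the following hold.

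- **Completeness.** If $G$ is 3-colorable, there are $T\subseteq X$ and $B\subseteq Y$ with $|T|=k_X$, $|B|=k_Y$ and $\Gamma(T)\subseteq B$.
- **Soundness.** Otherwise, all $T\subseteq X$ and $B\subseteq Y$ with $|T|\le 2k_X$ and $|B|\le 2^rk_Y$ satisfy $e(T,B)\le 2^{-r}Qk_X$.

### The idea

A natural reduction takes as vertices the (position, label) pairs of a probabilistically checkable proof, together with its accepting local views. The usual obstacle is that a dishonest solution can spend its budget on many labels at a few positions. It then collects far more local views than an honest proof does.

Our evaluation points remove this advantage. Take any family of views that is not too large. After a tiny fraction of incidences is deleted, each (position, label) pair lies in at most one view per direction. An honest proof attains this bound. A family that nearly attains it is nearly closed under moves in every direction, and walking from a single pair then reconstructs an entire proof. We express this as a bound on an operator norm, so tensor powers amplify the gap.

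## 2. Algebraic tools

### 2.1 Arithmetization

We use the standard zero-on-a-cube encoding (see [5]). Add isolated vertices so that $G$ has vertex set $\{0,1\}^{m/2}$. Let $p$ be an odd prime. Let $\mathrm{Adj},\mathrm{Eq}\in\mathbb F_p[z_1,\dots,z_m]$ be the multilinear extensions of the adjacency and equality indicators on ordered pairs of vertices.

Put $s=2m+2$. Call a vector of $s$ polynomials
$$F=(U,V,P_1,\dots,P_m,P'_1,\dots,P'_m)$$
*admissible* if:

- every component has degree at most 3 in each $z_i$;
- $U$ has degree 0 in $z_i$ for $i>m/2$, and $V$ has degree 0 in $z_i$ for $i\le m/2$.

We use the same word for vectors of polynomials in a subset of the variables. Consider the equations
$$U^3-U=\sum_i z_i(z_i-1)P_i, \tag{1}$$
$$\mathrm{Adj}\cdot(U^2+UV+V^2-1)+\mathrm{Eq}\cdot(U-V)=\sum_i z_i(z_i-1)P'_i. \tag{2}$$

**Lemma 4.** If $G$ is 3-colorable, then (1) and (2) have an admissible solution over $\mathbb F_p$. If they have an admissible solution over any field containing $\mathbb F_p$, then $G$ is 3-colorable.

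*Proof.* For $c,c'\in\{-1,0,1\}$, we have $c^2+cc'+c'^2=1$ exactly when $c\ne c'$.

Given a proper coloring with these three colors, let $U$ and $V$ be its multilinear extensions in the two blocks of variables. Both left sides vanish on $\{0,1\}^m$ and have individual degrees at most 3. Divide each successively by the polynomials $z_i(z_i-1)$. The remainder is multilinear and vanishes on the cube, so it is zero. The quotients are the required $P_i$ and $P'_i$.

Conversely, evaluate an admissible solution on the cube. By (1), $U$ takes values in $\{-1,0,1\}$. By (2) at pairs of equal vertices, $U$ and $V$ define the same coloring. By (2) at adjacent pairs, this coloring is proper. ∎

### 2.2 An axis-parallel low-degree test

This is a version of the test of Babai, Fortnow and Lund [4]. Probabilities are over a uniform point of the grid.

**Lemma 5.** Let $H$ be a set of $p\ge1000m$ elements of a field $\mathbb K$, and let $0\le d_1,\dots,d_m\le3$. Let $f,f_1,\dots,f_m:H^m\to\mathbb K$, where $f_i$ is a polynomial of degree at most $d_i$ on every line in direction $i$. Suppose
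$$\theta:=\sum_i\Pr[f\ne f_i]\le 1/1000.$$
Then some polynomial $P$ with $\deg_{z_i}P\le d_i$ for all $i$ satisfies $\Pr[f\ne P]\le2\theta+6m/p$.

*Proof.* Put $\theta_k=\frac1{500}(1-3/p)^k$, so that $\theta_m\ge1/1000$. We show by induction on $k\le m$ that, in $k$ variables, $\theta\le\theta_k$ implies the bound $2\theta+6k/p$. The case $k=0$ is trivial.

Give the slice $z_k=\beta$ the cost $\sum_{i\le k}\Pr[f\ne f_i\mid z_k=\beta]$. The average cost is $\theta$, so each of the $d_k+1\le4$ cheapest slices costs at most $\theta p/(p-3)\le\theta_{k-1}$. On each of them, induction gives a polynomial within distance $0.01$ of $f$, and hence within distance $0.012$ of $f_k$.

Interpolate these polynomials in $z_k$ to obtain $P$. If $P$ and $f_k$ agree at the $d_k+1$ chosen points of a line in direction $k$, they agree on the whole line. Thus
$$\rho:=\Pr[f\ne P]\le 4(0.012)+0.002=0.05.$$

To improve this bound, take a line $\lambda$ in direction $i$, and let $\rho_\lambda$ be the fraction of its points where $f\ne P$. If $f_i=P$ on $\lambda$, then $\rho_\lambda=\Pr_\lambda[f\ne f_i]$. Otherwise $f_i$ and $P$ agree at no more than three points of $\lambda$, so $1-\rho_\lambda\le\Pr_\lambda[f\ne f_i]+3/p$. In both cases,
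$$\rho_\lambda(1-\rho_\lambda)\le\Pr\nolimits_\lambda[f\ne f_i]+3/p.$$
The Efron–Stein inequality bounds the variance of a function on a product space by the sum, over directions, of its average variance on lines. For the indicator of $f\neq P$, it gives $\rho(1-\rho)\le\theta+3k/p$. Since $\rho\le1/2$, the claim follows. ∎

### 2.3 Recovering a polynomial from one value

Let $\Lambda=\mathbb F_p[y]$. The next lemma is a decoding form of the theorem of Kalev and Ta-Shma [15] that multiplicity codes are lossless expanders. We adapt their argument, which builds on [14].

**Lemma 6.** Let $h,\ell,D'$ be positive integers with $b:=h\ell D'<p$. Let $S\subseteq\Lambda$ consist of polynomials of degree at most $D'$, with $p|S|<h^\ell$. There are maps
$$\psi_u:\Lambda/((y-u)^\ell)\to\Lambda\qquad(u\in\mathbb F_p)$$
such that each $f\in S$ satisfies $\psi_u(f\bmod(y-u)^\ell)=f$ for all but at most $b$ values of $u$.

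*Proof.* Assume $S$ is nonempty. For $\Phi\in\mathbb F_p[Y_0,\dots,Y_{\ell-1}]$, write
$$\Phi[f]=\Phi(f,f',\dots,f^{(\ell-1)})\in\Lambda.$$
If $\Phi$ has individual degrees below $h$ and $f\in S$, then $\deg\Phi[f]\le b<p$. Requiring $\Phi[f]=0$ for all $f\in S$ therefore imposes at most $p|S|$ homogeneous linear conditions on $h^\ell$ coefficients. Choose a nonzero solution $\Phi_0$.

As long as $\Phi_i$ is nonconstant, let $\Phi_{i+1}$ be its partial derivative with respect to its variable of highest index. All individual degrees are below $p$, so this derivative is nonzero. The sequence ends with a nonzero constant.

For $f\in S$, let $i(f)$ be the least $i$ with $\Phi_{i+1}[f]\ne0$. Then $\Phi_0[f]=\dots=\Phi_{i(f)}[f]=0$. Call $u$ *regular for $f$* if $\Phi_{i(f)+1}[f]$ does not vanish at $u$. At most $b$ values of $u$ are not regular for $f$.

We claim that if $u$ is regular for both $f,g\in S$ and $f\equiv g\pmod{(y-u)^\ell}$, then $f=g$. The lemma follows: let $\psi_u$ return the member of $S$ in the given residue class for which $u$ is regular, and return 0 if there is none.

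To prove the claim, note that $\Phi_i[f]$ and $\Phi_i[g]$ have the same value at $u$ for every $i$. By regularity, the first index at which this value is nonzero equals both $i(f)+1$ and $i(g)+1$. So $i(f)=i(g)=:i$. Let $Y_j$ be the highest variable of $\Phi_i$.

Suppose $f\ne g$, and let $\nu$ be the order of vanishing of $g-f$ at $u$. Then $\ell\le\nu\le D'<p$. Hence $(g-f)^{(c)}$ has order exactly $\nu-c\ge1$ for each $c\le j$. Expanding $\Phi_i$ gives
$$0=\Phi_i[g]-\Phi_i[f]=\Phi_{i+1}[f]\cdot(g-f)^{(j)}+\text{other terms}.$$
Each other term contains a factor $(g-f)^{(c)}$ with $c<j$, or at least two factors $(g-f)^{(j)}$. So each has order greater than $\nu-j$. The first term has order exactly $\nu-j$, a contradiction. ∎

Our evaluation set is
$$H=\{(y-u)^\ell:u\in\mathbb F_p\}\subseteq\Lambda,\qquad |H|=p.$$

**Lemma 7.** In the setting of Lemma 6, there are maps $\mathrm{Dec}_\alpha:\Lambda\to\Lambda[Z]$, for $\alpha\in H$, with the following property. If $g=\sum_{c=0}^3g_cZ^c$ with all $g_c\in S$, then $\mathrm{Dec}_\alpha(g(\alpha))=g$ for all but at most $4b$ values of $\alpha$.

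*Proof.* Let $\alpha=(y-u)^\ell$. On input $\sigma_0$, do the following for $c=0,1,2,3$. Put $\hat g_c=\psi_u(\sigma_c\bmod\alpha)$, and let $\sigma_{c+1}$ be the quotient of $\sigma_c-\hat g_c$ on division by $\alpha$. Output $\sum_c\hat g_cZ^c$.

For all but $4b$ values of $u$, the map $\psi_u$ recovers all four $g_c$. For such $u$ and $\sigma_0=g(\alpha)$, induction gives $\sigma_c=\sum_{j\ge c}g_j\alpha^{j-c}\equiv g_c\pmod\alpha$, and so $\hat g_c=g_c$. ∎

We apply $\mathrm{Dec}_\alpha$ to vectors componentwise. The decoders depend on $S$ and are used only in the analysis.

## 3. The construction

**Parameters.** Choose a prime $p$ with $2^{4r}<p\le2^{4r+1}$, and put
$$h=2^{2r},\qquad R=4rm^{12},\qquad \ell=4mR,\qquad D=3\ell m,$$
$$b=2h\ell D,\qquad \eta=\frac{24sb}{p},\qquad q=p^2,\qquad \Delta=\binom m2 .$$
Since $r\ge m$, the numbers $s,R,\ell,D$ are all $r^{O(1)}$. Hence $\eta\le r^{O(1)}2^{-2r}$, and for large $m$,
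$$b<p,\qquad \eta\le m^{-5},\qquad 2R\eta\le2^{-r-1}. \tag{3}$$

**Symbols.** A *symbol* is a pair $(x,\sigma)\in H^m\times\Lambda^s$ such that:

- every entry of $\sigma$ has degree at most $D$ in $y$;
- (1) and (2) hold in $\Lambda$ when $z$ is replaced by $x$ and $F$ by $\sigma$.

Let $\mathcal A$ be the set of symbols.

**Views.** A *view* consists of:

- a *direction* $\{i,j\}\subseteq[m]$ with $i<j$;
- values in $H$ for the other $m-2$ coordinates, which specify a plane of $q$ points in $H^m$;
- an admissible vector $g\in\Lambda[z_i,z_j]^s$ whose coefficients have degree at most $D$ in $y$.

We require that $(x,g(x_i,x_j))$ be a symbol for every point $x$ of the plane. The view *contains* these $q$ symbols. Let $\mathcal V$ be the set of views.

**The graph.** Put $X=\mathcal V^R$ and $Y=\mathcal A^R$. Join $(t_1,\dots,t_R)$ to $(a_1,\dots,a_R)$ if $t_c$ contains $a_c$ for every $c$. Set
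$$Q=q^R,\qquad k_X=(\Delta p^{m-2})^R,\qquad k_Y=p^{mR}.$$
Every vertex of $X$ has degree $Q$, and
$$Qk_X=\Delta^Rk_Y. \tag{4}$$

There are $p^{O(sD)}=2^{O(m^{15}r^2)}$ candidate symbols and views, and each can be checked directly. Taking $R$-tuples gives the running time $2^{O(m^{27}r^3)}$.

**Completeness.** Suppose $G$ is 3-colorable, and take the solution $F$ over $\mathbb F_p$ from Lemma 4. Substituting elements of $H$ for any of its variables produces $y$-degrees at most $3\ell m=D$. So the $p^m$ pairs $(x,F(x))$ are symbols. The restrictions of $F$ to the $\Delta p^{m-2}$ planes are views, and they contain only these symbols. The $R$-th powers of these two sets are the required $B$ and $T$.

## 4. Soundness

**Proposition 8.** Suppose $G$ is not 3-colorable. Let $\mathcal U$ be any set of at most $p^{mR+1}$ views. One can declare at least a $1-\eta$ fraction of the symbols of each $t\in\mathcal U$ to be *good for $t$*, so that the $0/1$ matrix $M\in\mathbb R^{\mathcal U\times\mathcal A}$ of good incidences has operator norm satisfying
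$$\|M\|^2\le(1-m^{-12})\,q\Delta.$$

*Proof.*

**Step 1: good incidences.** Let $S\subseteq\Lambda$ contain all coefficients of the polynomials of the views in $\mathcal U$, and all coefficients of their restrictions to the axis-parallel lines of their planes. Zero coefficients are included. Members of $S$ have degree at most $D+3\ell\le2D$. Each view contributes at most $16s+8ps\le p^2$ of them. Since $p\le h^3$,
$$p|S|\le p^{mR+4}<p^{4mR/3}\le h^\ell.$$
So Lemma 7 applies with $D'=2D$. We use this one family of decoders for all views and all directions.

Let $t\in\mathcal U$ have direction $\{i,j\}$ and polynomial $g=\sum_{c=0}^3g_c(z_j)z_i^c$. Call its symbol $a=(x,\sigma)$ *good for $t$* if
$$\mathrm{Dec}_{x_i}(\sigma)=g(Z,x_j),\qquad \mathrm{Dec}_{x_j}(\sigma)=g(x_i,Z), \tag{5}$$
$$\mathrm{Dec}_{x_j}(g_c(x_j))=g_c(Z)\quad\text{for }c=0,1,2,3. \tag{6}$$
By Lemma 7, each of these six vector conditions fails on at most a $4sb/p$ fraction of the plane. So at most an $\eta$ fraction of the symbols of $t$ are not good for $t$.

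*Each symbol is good for at most one view of each direction.* Indeed, $x$ and the direction determine the plane. The first equation in (5) determines the vectors $g_c(x_j)$, and (6) then determines $g$.

For the rest of the proof, suppose that $\|M\|^2>(1-m^{-12})q\Delta$. We show that $G$ is 3-colorable. Put $\delta=2m^{-5}$, so that $\eta\le\delta$. Distances between distributions are total variation distances.

**Step 2: a distribution that fits every direction.** Choose a unit vector $v\in\mathbb R^{\mathcal A}$ with $\|Mv\|=\|M\|$, and define the distribution $\mu(a)=v(a)^2$. We claim:

> (∗) For each direction there is a distribution on the views in $\mathcal U$ of that direction, such that a uniform symbol of a random view has law within $\delta$ of $\mu$.

Put $c_t=(Mv)_t/q$. For each direction, put $\theta=q\sum_tc_t^2$, summing over the views of that direction. Their good sets are disjoint and have size at most $q$, so Cauchy–Schwarz gives $\theta\le1$. The $\Delta$ values of $\theta$ sum to $\|Mv\|^2/q>(1-m^{-12})\Delta$. Hence each satisfies $1-\theta\le\Delta m^{-12}\le m^{-10}$.

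Fix a direction. Let $w(a)=c_t$ if $a$ is good for a view $t$ of this direction, and let $w(a)=0$ otherwise. Then $\langle v,w\rangle=\theta$ and $\|w\|^2\le\theta$, so $\|v-w\|^2\le1-\theta$.

Pick $t$ with probability $qc_t^2/\theta$, and let $\mu'$ be the law of a uniform symbol of $t$. Then $\mu'(a)\ge w(a)^2$ for all $a$. Therefore
$$\sum_a(\mu(a)-\mu'(a))^+\le\sum_a|v(a)^2-w(a)^2|\le\|v-w\|\,\|v+w\|\le2m^{-5}.$$
This proves (∗).

**Step 3: moves.** For any $a=(x,\sigma)\in H^m\times\Lambda^s$ and $i\in[m]$, regard $\mathrm{Dec}_{x_i}(\sigma)$ as a vector of polynomials in $z_i$. Delete the terms forbidden by admissibility, and call the result $L_i(a)$. For $\beta\in H$, define
$$\tau_i^\beta(a)=\bigl(x\text{ with }x_i\text{ replaced by }\beta,\ \ L_i(a)(\beta)\bigr).$$
Suppose $a$ is good for a view $t$ whose direction contains $i$. By (5), $\tau_i^\beta(a)$ is then the symbol of $t$ at the new position.

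Let $a\sim\mu$, and let $\beta,\beta'$ be uniform in $H$, all independent. We claim:

- **(A)** The law of $\tau_i^\beta(a)$ is within $3\delta$ of $\mu$.
- **(B)** For $i\ne j$, we have $\tau_i^\beta\tau_j^{\beta'}(a)=\tau_j^{\beta'}\tau_i^\beta(a)$ except with probability at most $4\delta$.

For both claims, apply (∗) to the direction $\{i,j\}$, taking any $j\ne i$ for (A). At a cost of $\delta$, we may replace $a$ by a uniform symbol of a random view $t$.

For (A), $a$ is good for $t$ except with probability $\eta$. When it is good, the move agrees with resampling coordinate $i$ inside $t$. Resampling gives a uniform symbol of $t$, whose law is within $\delta$ of $\mu$. The total error is at most $2\delta+\eta$.

For (B), consider $a$ and the two symbols of $t$ obtained from it by setting $x_i=\beta$ or by setting $x_j=\beta'$. Each of the three is uniform in $t$. If all three are good for $t$, both compositions give the symbol of $t$ at $(\beta,\beta')$. The total error is at most $\delta+3\eta$.

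**Step 4: a global table.** Let $a\sim\mu$, let $z$ be an independent uniform point of $H^m$, and write $\tau_i=\tau_i^{z_i}$. Apply to $a$ any sequence of moves with distinct indices. By (A) and induction, the result has law within $3m\delta$ of $\mu$. The result is also independent of the unused coordinates of $z$.

Define $f_a,f_{a,i}:H^m\to\Lambda^s$ by
$$(z,f_a(z))=\tau_m\cdots\tau_1(a),$$
$$(z,f_{a,i}(z))=\tau_i\,\tau_m\cdots\tau_{i+1}\tau_{i-1}\cdots\tau_1(a).$$
In the second expression, the argument of the last move $\tau_i$ does not depend on $z_i$. So for each fixed $a$, the function $f_{a,i}$ is an admissible polynomial vector on every line in direction $i$.

The two sequences of moves differ by at most $m$ adjacent transpositions. By (B), each transposition changes the result with probability at most $3m\delta+4\delta\le4m\delta$. Hence
$$\Pr_{a,z}[f_a(z)\ne f_{a,i}(z)]\le4m^2\delta.$$
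Since $\mu$ is supported on symbols, $(z,f_a(z))$ is a symbol except with probability $3m\delta$. By averaging, we can fix $a$ such that
$$\sum_i\Pr_z[f_a\ne f_{a,i}]+\Pr_z[(z,f_a(z))\notin\mathcal A]\le5m^3\delta=\frac{10}{m^2}. \tag{7}$$

**Step 5: a coloring.** Apply Lemma 5 over $\mathbb K=\mathbb F_p(y)$ to each of the $s\le3m$ components of $f_a$, with the degree bounds given by admissibility. This yields an admissible $F$ over $\mathbb K$ with
$$\Pr_z[F(z)\ne f_a(z)]\le3m\left(\frac{20}{m^2}+\frac{6m}p\right).$$
Together with (7), this shows that for large $m$, $F$ satisfies (1) and (2) on at least half of $H^m$.

In each equation, the difference of the two sides has total degree at most $9m$ in $z$. Since $9m/p<1/2$, the Schwartz–Zippel lemma shows that both equations hold identically. By Lemma 4, $G$ is 3-colorable, a contradiction. ∎

**Proof of Theorem 3.** Only soundness remains. Suppose $G$ is not 3-colorable, $|T|\le2k_X$ and $|B|\le2^rk_Y$. Let $\mathcal U$ be the set of views that occur as a coordinate of some member of $T$. Then $|\mathcal U|\le2Rk_X\le p^{mR+1}$, so Proposition 8 applies.

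First count the edges leaving $T$ in which some coordinate is not a good incidence. By a union bound and (3), there are at most
$$R\eta Q|T|\le2^{-r-1}Qk_X.$$
By (4), the number of remaining edges between $T$ and $B$ is
$$\begin{aligned}
\mathbf 1_T^{\top}M^{\otimes R}\mathbf 1_B
&\le\|M\|^R\sqrt{|T||B|}\\
&\le(1-m^{-12})^{R/2}\sqrt{2^{r+1}\,Qk_X\,\Delta^Rk_Y}\\
&\le2^{-2r}\,2^{(r+1)/2}\,Qk_X\ \le\ 2^{-r-1}Qk_X.
\end{aligned}$$
Adding the two bounds proves the theorem. ∎

## 5. Proof of Theorem 1

Apply Theorem 3 with $r=m^c$, where $c$ is a large integer constant. The reduction runs in quasi-polynomial time. Each instance below has size $N$ with $\log N=O(r^{3+27/c})$. Thus $2^r>2^{(\log N)^{1/3-\varepsilon}}$ for large $c$ and $n$. Since 3-colorability is NP-complete, it suffices to exhibit a gap of $2^r$.

**Densest $k$-Subgraph.** Replace each vertex of $X$ by $k_Y$ copies and each vertex of $Y$ by $k_X$ copies. Join copies of adjacent vertices. Put $k=2k_Xk_Y$, and add $k$ isolated vertices. If $G$ is 3-colorable, the copies of $T\cup B$ are $k$ vertices spanning $k_Xk_Y\cdot Qk_X$ edges.

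Otherwise, take any set of at most $k$ vertices. Let $\xi_t$ and $\zeta_a$ be the fractions it contains of the copies of $t\in X$ and $a\in Y$. Then $\sum\xi_t\le2k_X$ and $\sum\zeta_a\le2k_Y$, and the set spans
$$k_Xk_Y\sum_{t\sim a}\xi_t\zeta_a$$
edges. This expression is linear in each of $\xi$ and $\zeta$, and both range over polytopes with $0/1$ vertices. Its maximum is therefore attained at $0/1$ vectors. By soundness, it is at most $2^{-r}k_Xk_Y\cdot Qk_X$.

**Minimum $k$-Union.** Use the sets $\Gamma(t)$ for $t\in X$, with $k=k_X$. If $G$ is 3-colorable, some $k$ of them have a union of size at most $k_Y$. Otherwise every $T$ of size $k$ has $|\Gamma(T)|>2^rk_Y$, because $e(T,\Gamma(T))=Qk_X$.

**Decision forests.** Make each vertex of the D$k$S instance a product of price 1. For each edge $ij$, create a tree that tests $i$ and, if $i$ is offered, tests $j$. It buys $j$ if both are offered, and otherwise buys nothing. Give all trees equal probability. The revenue of an assortment is then the fraction of edges it spans. ∎

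## 6. Proof of Theorem 2

We use the following explicit extractor.

**Theorem (Raz, Reingold and Vadhan [21]).** For fixed $\varepsilon>0$ and all positive integers $\kappa\le L$, there is a polynomial-time computable map
$$\mathrm{Ext}:\{0,1\}^L\times\{0,1\}^d\to\{0,1\}^\kappa,\qquad d=O(\log^3L),$$
with the following property. If the first argument takes no value with probability above $2^{-\kappa}$, and the second is independent and uniform, then the output is within $\varepsilon$ of uniform.

### 6.1 Hashing the right side

Fix a small rational $\varepsilon>0$. Apply Theorem 3 with $r=m$, and write $k=k_X$. If $|X|\le k$, the only candidate for $T$ in the completeness case is $X$ itself, and the two cases can be told apart directly. So assume $|X|>k$.

Put $\kappa=\lfloor\log k_Y\rfloor+r-1$ and $J=\{0,1\}^\kappa$. Identify $Y$ with a subset of $\{0,1\}^L$, where $\kappa\le L=m^{O(1)}$. Then $d=O(\log^3m)=o(r)$.

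For $t\in X$ and $j\in J$, let $W(t,j)$ be the probability that $\mathrm{Ext}$ outputs $j$ on a uniform neighbor of $t$ and a uniform seed. For $\xi\in[0,1]^X$, put
$$\omega_j(\xi)=\frac{|J|}{k}\sum_{t\in X}\xi_tW(t,j).$$

**Lemma 9.** For large $n$, the following hold.

1. If $G$ is 3-colorable, there are $T\subseteq X$ and $J^*\subseteq J$ with $|T|=k$, $|J^*|\le\varepsilon|J|$ and $\sum_{j\in J^*}\omega_j(\mathbf 1_T)=|J|$.
2. Otherwise, every $\xi\in[0,1]^X$ with $\sum_t\xi_t\le k+1$ and every $J'\subseteq J$ satisfy
$$\sum_{j\in J'}\omega_j(\xi)\le|J'|+3\varepsilon|J|.$$

*Proof.* For part 1, take $T$ and $B$ from Theorem 3, and let $J^*=\mathrm{Ext}(B\times\{0,1\}^d)$. For $t\in T$, the distribution $W(t,\cdot)$ is supported on $J^*$. Also
$$|J^*|\le2^dk_Y\le2^{d+2-r}|J|\le\varepsilon|J|.$$

For part 2, the left side is linear and nondecreasing in $\xi$. So we may assume $\xi=\mathbf 1_T$ with $|T|=k+1$. Let $a$ be a uniform neighbor of a uniform member of $T$. Let $B$ be the set of values that $a$ takes with probability above $1/(2^rk_Y)$. Then $|B|\le2^rk_Y$, and soundness gives $\Pr[a\in B]\le2^{-r}$.

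Conditioned on $a\notin B$, no value has probability above $2/(2^rk_Y)\le2^{-\kappa}$. Hence the output of $\mathrm{Ext}$ on $a$ is within $\varepsilon+2^{-r}$ of uniform. Since $k\ge 2^r$, for large $n$ we obtain
$$\sum_{j\in J'}\omega_j(\mathbf 1_T)\le\frac{k+1}{k}\Bigl(|J'|+(\varepsilon+2^{-r})|J|\Bigr)\le|J'|+3\varepsilon|J|.\qquad∎$$

### 6.2 The four problems

**(a) Markov chains.** In this model, a customer starts at a random product and follows a Markov chain on the products and a no-purchase state. She buys the first offered product she visits.

Create a *basic* product of price 1 for each $j\in J$. For each $t\in X$, create $|J|$ *premium* copies, each of price $\pi=|J||X|/k$. At most $(k+1)|J|$ products may be offered. The chain is as follows.

- The customer starts at a uniform basic product.
- From $j$, she moves to each copy of $t$ with probability $W(t,j)/(|J||X|)$. These probabilities sum to at most 1, and she leaves with the remaining probability.
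- From a premium product that is not offered, she leaves.

Given a feasible assortment, let $\xi_t$ be the fraction of the copies of $t$ that are offered. Then $\sum_t\xi_t\le k+1$. Let $J'$ be the set of basic products that are not offered. The revenue is exactly
$$\frac1{|J|}\Bigl(|J\setminus J'|+\sum_{j\in J'}\omega_j(\xi)\Bigr). \tag{8}$$

If $G$ is 3-colorable, offer $J\setminus J^*$ and all copies of the members of $T$. This assortment is feasible and earns at least $2-\varepsilon$. Otherwise, Lemma 9 bounds (8) by $1+3\varepsilon$ for every feasible assortment. As $\varepsilon$ is arbitrary, this proves (a).

**(b) Max-DiCut.** The task is to choose a vertex set, of size at most a given bound, that maximizes the weight of the arcs leaving it. Take the products and one sink as vertices, with the same size bound as in (a). Add an arc of weight $1/|J|$ from each $j$ to the sink. Add an arc of weight $W(t,j)/(k|J|)$ from each copy of $t$ to $j$.

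Choosing the sink never helps. For a set of products, the cut weight equals (8), so the same gap holds. Adding isolated vertices gives the result for a prescribed exact size as well.

**(c) Rankings.** Here a customer draws a random list of products and buys the first offered one. The chain in (a) visits at most two products, so it is a distribution over lists of length at most two. This gives the hardness.

For the matching algorithm, let $\chi$ be the indicator of the assortment and let $\rho_i$ be the prices. A list $(i,j)$ earns $\rho_i\chi_i+\rho_j\chi_j(1-\chi_i)$. This is the cut weight of an arc from $i$ to a sink plus that of an arc from $j$ to $i$. The algorithm of [1], run for each allowed size, therefore guarantees $1/2$.

**(d) Customization.** Here the seller stocks a limited number of products and shows each customer type a subset of the stock. A type with preference weights $v_i\ge0$, when shown a set $C$, buys $i\in C$ with probability $v_i/(1+\sum_{i'\in C}v_{i'})$.

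Keep the products and the capacity from (a), and raise the premium price to $\pi/\varepsilon$. Create one equally likely type for each $j\in J$. Type $j$ gives weight $1/\varepsilon$ to basic product $j$, weight 0 to the other basic products, and weight $\varepsilon W(t,j)/(|J||X|)$ to each copy of $t$. Its premium weights sum to at most $\varepsilon$.

Let $\xi$ describe the stocked premium copies. Showing type $j$ only its basic product earns $1/(1+\varepsilon)$. Showing it all stocked premium copies earns at least $\omega_j(\xi)/(1+\varepsilon)$. So if $G$ is 3-colorable, the optimum is at least $(2-\varepsilon)/(1+\varepsilon)$.

Any subset without product $j$ earns at most $\omega_j(\xi)$ from type $j$. Any subset with it earns at most $1+\varepsilon\omega_j(\xi)$. If $G$ is not 3-colorable, apply Lemma 9 to the set $J'$ of types not shown their basic product, and also to all of $J$. The revenue is at most $(1+3\varepsilon)+\varepsilon(1+3\varepsilon)$. The ratio of the two bounds tends to $1/2$ as $\varepsilon\to0$. ∎

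## 7. What remains open

Our reduction takes quasi-polynomial time even for a constant gap, so it does not give these bounds from $\mathrm P\ne\mathrm{NP}$ alone. The factor in Theorem 1 is smaller than the $2^{(\log N)^{1-\varepsilon}}$ that [17] obtains from a much stronger hypothesis. It remains open whether $\mathrm{NP}\not\subseteq\mathrm{QP}$ implies that larger factor.
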